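\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Aff}{Aff}
\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cP{\mathcal{P}}

\begin{document}
\title[Singular vectors on nondegenerate curves]{Singular vectors on nondegenerate curves: an asymptotically sharp bound for the packing dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Almost no point of a nondegenerate curve in $\R^n$ is singular. We prove that the singular points, and even those which are singular on average, form a set of packing dimension at most $1-\frac1{n+2}$. The same bound on the codimension holds on every analytic manifold not contained in a hyperplane. The bound is nearly attained: on a Baire generic affine image of any nondegenerate curve the singular points have packing dimension at least $1-\frac1{n+1}$, although their Hausdorff dimension is at most $\frac1{n+1}$. The upper bound comes from an integral inequality for a height function which records contact of every order between the curve and rational subspaces.
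\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$ and put $N=n+1$. For $P=(p_0,\dots,p_n)\in\R^N$ and $\xi\in\R^n$ write
\[
P(\xi)=p_0+p_1\xi_1+\dots+p_n\xi_n,\qquad H(P)=\max_{1\le i\le n}|p_i|.
\]
The vector $\xi$ is {\sl singular\/} if for every $\varepsilon>0$ and all large $Q$ there is $P\in\Z^N$ with
\begin{equation}\label{eq:sing}
|P(\xi)|<\varepsilon Q^{-n}\quad\text{and}\quad 0<H(P)\le Q.
\end{equation}
For $s\ge0$ let
\begin{equation}\label{eq:lambda}
\lambda(\xi,s)=\min_{P\in\Z^N\smallsetminus\{0\}}e^{-s/N}\max\big(e^s|P(\xi)|,H(P)\big).
\end{equation}
This is the length of a shortest vector in a unimodular lattice moving under the flow $\diag(e^{ns/N},e^{-s/N},\dots,e^{-s/N})$. By Dani's correspondence \cite{Dani}, $\xi$ is singular exactly when $\lambda(\xi,s)\to0$ as $s\to\infty$.

The size of the set of singular vectors in $\R^n$ is well understood. Cheung \cite{Che} and Cheung and Chevallier \cite{CC} showed that its Hausdorff codimension is $\frac n{n+1}$. Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM} extended the upper bound on the dimension to matrices, and to trajectories which diverge only on average. Das, Fishman, Simmons and Urba\'nski \cite{DFSU} proved the matching lower bound and showed that the Hausdorff and packing dimensions agree.

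Much less is known on submanifolds. Singular vectors have measure zero on the parabola by Davenport and Schmidt \cite{DS}, and on all nondegenerate manifolds by Kleinbock and Weiss \cite{KW}. Singular vectors lying on no rational hyperplane exist on rational conics \cite{Roy}, on certain other planar curves \cite{Mos}, and on analytic manifolds of dimension at least two \cite{KMW}. Bugeaud, Cheung and Chevallier \cite{BCC} asked for the dimension of the set of singular points on the Veronese curve $(x,\dots,x^n)$, because of its connection with Wirsing's conjecture. Dimension bounds have since been found for self-similar sets \cite{Kha2,AG}, for affine subspaces \cite{SY}, and for curves tangent to suitable copies of $\mathrm{SL}(2,\R)$ \cite{Kha1}. None of these results applies to a nondegenerate curve in $\R^n$, and we know of no published bound smaller than $1$ in that case.

We call a map $f:I\to\R^n$ on a compact interval a {\sl nondegenerate curve\/} if it is of class $C^n$ and $\det(f',\dots,f^{(n)})$ vanishes nowhere. For $\varepsilon,T>0$ and $0<\delta\le1$ put
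\begin{equation}\label{eq:Z}
Z(\varepsilon,\delta,T)=\Big\{\xi\in\R^n:\big|\{s\in[0,T]:\lambda(\xi,s)<\varepsilon\}\big|\ge\delta T\Big\},
\end{equation}
where $|\cdot|$ is Lebesgue measure. Say that $\xi$ is {\sl $\delta$-singular on average\/} if for all $\varepsilon>0$ and $\delta'<\delta$ it belongs to $Z(\varepsilon,\delta',T)$ for all large $T$. Singular vectors have this property with $\delta=1$. We write $\dim_H$ and $\dim_P$ for Hausdorff and packing dimension, so that $\dim_H\le\dim_P$. Our first result is

\begin{thm}\label{thm:curve}
Let $f:I\to\R^n$ be a nondegenerate curve and let $0<\delta\le1$. Then
\[
\dim_P\{x\in I:f(x)\text{ is $\delta$-singular on average}\}\le1-\frac\delta{n+2}.
\]
In particular, the singular points on the curve have packing dimension at most $1-\frac1{n+2}$.
\end{thm}

The estimates behind this theorem are uniform in the curve, so they pass to manifolds.

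\begin{cor}\label{cor:manifold}
Let $U\subset\R^d$ be open and connected, and let $f:U\to\R^n$ be a real analytic map whose image lies in no affine hyperplane. Then the set of $x\in U$ for which $f(x)$ is $\delta$-singular on average has packing dimension at most $d-\frac\delta{n+2}$.
\end{cor}

Let $w_n^*(x)$ be the supremum of all $w$ such that infinitely many algebraic numbers $\alpha$ of degree at most $n$ satisfy $|x-\alpha|<\mathrm{ht}(\alpha)^{-w-1}$, where $\mathrm{ht}$ is the naive height. Wirsing's conjecture asserts that $w_n^*(x)\ge n$ for every transcendental real $x$.

\begin{cor}\label{cor:wirsing}
The transcendental real numbers with $w_n^*(x)<n$ form a set of packing dimension at most $1-\frac1{n+2}$.
\end{cor}

One might expect a curve to inherit the codimension $\frac n{n+1}$ from $\R^n$, in which case Theorem~\ref{thm:curve} would be far from the truth. Our second result shows that it is in fact close to it. Denote by $\Aff(\R^n)$ the group of invertible affine maps.

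\begin{thm}\label{thm:generic}
Let $f:I\to\R^n$ be a nondegenerate curve. For all $g$ in a residual subset of $\Aff(\R^n)$, the set $X_g=\{x\in I:g(f(x))\text{ is singular}\}$ satisfies
\[
\dim_PX_g\ge1-\frac1{n+1}\qquad\text{and}\qquad\dim_HX_g\le\frac1{n+1}.
\]
\end{thm}

A nondegenerate curve meets each hyperplane in a finite set, so the lower bound is not due to points on rational hyperplanes. Taking $f$ to be the Veronese curve, we see that it is realized by polynomial curves of degree $n$. The two theorems together give
\begin{equation}\label{eq:sandwich}
\frac1{n+2}\ \le\ 1-\sup_f\dim_P\{x:f(x)\text{ is singular}\}\ \le\ \frac1{n+1}.
\end{equation}
Thus the smallest possible packing codimension is $\frac1n+O(n^{-2})$. Also, the equality of Hausdorff and packing dimension which holds in $\R^n$ fails on curves. We do not determine the exact value in \eqref{eq:sandwich}. Nor do we determine the Hausdorff dimension on the Veronese curve itself, so the question in \cite{BCC} remains open.

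Theorem~\ref{thm:curve} and its corollaries follow from a large deviation estimate, which is the main technical result of the paper.

\begin{thm}\label{thm:main}
Let $f:I\to\R^n$ be a nondegenerate curve, let $0<c<\frac1{n+2}$ and $0<\delta\le1$. There are $\varepsilon>0$ and $C>0$ such that for all $T>0$
\[
\big|\{x\in I:f(x)\in Z(\varepsilon,\delta,T)\}\big|\le Ce^{-c\delta T}.
\]
The constants depend on $f$ only through $|I|$, an upper bound for its $C^n$ norm, a lower bound for $|\det(f',\dots,f^{(n)})|$, and a modulus of continuity for $f^{(n)}$.
\end{thm}

\begin{remark}
We use the method of integral inequalities of Eskin, Margulis and Mozes \cite{EMM}. From \cite{KKLM} we take the idea of working at critical exponents which depend on the rank, with a loss that is only polynomial in the length of a step, and of iterating with long steps.

The difficulty on a curve is that an arc of length $e^{-s}$ looks like a line to the lattice at time $s$. Linear forms nearly tangent to the arc may then be contracted along all of it. We therefore use a family of norms, indexed by a parameter $t$, which weigh the first $n$ derivatives of a form along the curve. Weighing a derivative in this way goes back to Bernik, Kleinbock and Margulis \cite{BKM}. Our height function is a sum over $t$. The exponent in each term depends on the order of contact which is possible for that $t$, namely $\lfloor t/s\rfloor$.
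\end{remark}

In \S\ref{sec:deduce} we derive Theorem~\ref{thm:curve} and its corollaries from Theorem~\ref{thm:main}. The latter is proved in \S\S\ref{sec:estimates}--\ref{sec:iterate}. Theorem~\ref{thm:generic} is proved in \S\ref{sec:generic}, independently of the rest.

\section{Proofs assuming Theorem~\ref{thm:main}}\label{sec:deduce}

We will use two immediate consequences of \eqref{eq:lambda}:
\begin{equation}\label{eq:lip}
\lambda(\xi,s')\le e^{|s-s'|}\lambda(\xi,s),\qquad
\lambda(\xi',s)\le\big(1+e^s\|\xi-\xi'\|_1\big)\lambda(\xi,s).
\end{equation}
Recall also that packing dimension is countably stable and is bounded by upper box dimension.

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Fix $c<\frac1{n+2}$ and $\delta'<\delta$, and let $\varepsilon$ be given by Theorem~\ref{thm:main} for $c,\delta'$. By \eqref{eq:lip} there is $\varepsilon'>0$ such that, for every $T$, the $e^{-T}$-neighborhood in $I$ of $f^{-1}Z(\varepsilon',\delta',T)$ lies in $f^{-1}Z(\varepsilon,\delta',T)$. The set in the theorem is contained in the union over $T_0\in\N$ of the sets
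\[
\bigcap_{T\ge T_0}f^{-1}Z(\varepsilon',\delta',T).
\]
For $T\ge T_0$, the $e^{-T}$-neighborhood in $I$ of such a set has measure at most $Ce^{-c\delta'T}$. Its upper box dimension is therefore at most $1-c\delta'$. Now let $c\to\frac1{n+2}$ and $\delta'\to\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifold}]
Choose $n+1$ points of $U$ whose images are affinely independent, and a path in $U$ through them. Approximating it, we obtain a polynomial path $\gamma:[0,1]\to U$ such that $1,f_1\circ\gamma,\dots,f_n\circ\gamma$ are linearly independent. These functions are analytic, so their Wronskian is nonzero at some $u_0\in(0,1)$. Put $\beta(u)=\gamma(u_0+u)-\gamma(u_0)$ and $f_z(u)=f(z+\beta(u))$. The function
\[
W(z)=\det\big(f_z'(0),\dots,f_z^{(n)}(0)\big)
\]
is analytic on $U$ and is nonzero at $\gamma(u_0)$. Its zero set lies in a countable union of smooth hypersurfaces and may be discarded.

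Suppose $W(z_0)\ne0$. Choose $r,r'>0$ so small that $\|\beta(u)\|\le r$ for $|u|\le r'$, and that Theorem~\ref{thm:main} applies with the same constants to all the curves $f_z:[-r',r']\to\R^n$ with $\|z-z_0\|\le2r$. For any measurable subset $E$ of the ball of radius $r$ about $z_0$ we have
\[
2r'|E|=\int_{\|z-z_0\|\le2r}\big|\{u\in[-r',r']:z+\beta(u)\in E\}\big|\,dz.
\]
Hence the part of $f^{-1}Z(\varepsilon,\delta',T)$ in this ball has measure $O(e^{-c\delta'T})$. We conclude as in the preceding proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wirsing}]
Let $\hat w_n(x)$ be the supremum of all $w$ such that, for every large $Q$, there is $P\in\Z^N$ with $0<H(P)\le Q$ and $|P(x,\dots,x^n)|\le Q^{-w}$. If $(x,\dots,x^n)$ is not singular, then $\hat w_n(x)=n$. Bugeaud and Laurent \cite{BL} proved that $w_n^*(x)\ge\hat w_n(x)/(\hat w_n(x)-n+1)$ for transcendental $x$. So $w_n^*(x)<n$ forces $(x,\dots,x^n)$ to be singular, and Theorem~\ref{thm:curve} applies.
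\end{proof}

\section{Estimates for averages over short arcs}\label{sec:estimates}

\subsection*{Notation}
Until the end of \S\ref{sec:iterate} we fix a nondegenerate curve $f$ and a number $0<c<\frac1{n+2}$, and we put
\[
\eta=\min\Big(c,\ \frac{1-c(n+2)}n\Big).
\]
Constants implied by $\ll$, $\asymp$ and $O(\cdot)$ depend only on $n$, $c$ and the data of $f$ listed in Theorem~\ref{thm:main}. In particular they do not depend on the parameters $s,t,\Delta$ below, unless a subscript says so. We write $a_+=\max(a,0)$, and $|\cdot|$ for the standard Euclidean norm on $\R^N$ and its exterior powers.

We abbreviate $P(f(x))$ to $P(x)$. The linear map
\[
\cJ_x:P\mapsto\big(P(x),P'(x),\dots,P^{(n)}(x)\big)
\]
and its inverse are bounded uniformly in $x\in I$. For $s>0$ and $t\in\R$ define a Euclidean norm on $\R^N$ by
\begin{equation}\label{eq:norm}
\|P\|_{x,s,t}^2=|\det\cJ_x|^{-2/N}\sum_{i=0}^ne^{2(t-is)_+}|P^{(i)}(x)|^2,
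\end{equation}
and use the same symbol for the induced norms on exterior powers. In this norm $\Z^N$ has covolume $e^{D(s,t)}$, where
\[
D(s,t)=\sum_{i=0}^n(t-is)_+.
\]
If we put $\sigma_P(x,s)=\max_ie^{-is}|P^{(i)}(x)|$, then
\begin{equation}\label{eq:normsigma}
\|P\|_{x,s,t}\asymp\max\big(|P|,e^t\sigma_P(x,s)\big).
\end{equation}
Since $e^{-ns}|P|\ll\sigma_P(x,s)$, Taylor's formula and the uniform continuity of $f^{(n)}$ give a constant $\rho\in(0,1)$ such that
\begin{equation}\label{eq:taylor}
e^{-is}|P^{(i)}(y)-P^{(i)}(x)|\le\tfrac12\sigma_P(x,s)\qquad(0\le i\le n)
\end{equation}
for all $P$ whenever $|y-x|\le\rho e^{-s}$.

In what follows $\Delta$ is a large number, $s$ is large in terms of $\Delta$, and $s'=s+\Delta$. Further, $B\subset I$ is an interval of length $\rho e^{-s}$, $x$ is a point of $B$, and $\E_B$ denotes the average over $y\in B$. We write $y=x+e^{-s}u$, so that $u$ runs over a subinterval of $[-1,1]$ of length $\rho$.

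For $1\le j\le n$ put $\gamma_j=\frac1j-c>0$ and
\[
F_j(t,\ell)=ct+\gamma_j(t-\ell)=\frac tj-\gamma_j\ell.
\]
Let $m(s,t)=\min\big(n,\max(1,\lfloor t/s\rfloor)\big)$. For $1\le k\le n$ define
\begin{equation}\label{eq:Psi}
\Psi_k(s,t,\ell)=\begin{cases}F_{m(s,t)}(t,\ell)&\text{if }\ell\ge t,\\ F_{N-k}(t,\ell)&\text{if }\ell\le t.\end{cases}
\end{equation}
As a function of $\ell$ this is continuous and strictly decreasing. Note that for $i\le j$
\begin{equation}\label{eq:order}
F_i\le F_j\ \text{ where }\ell\ge t,\qquad F_i\ge F_j\ \text{ where }\ell\le t.
\end{equation}
Finally, for a nonzero decomposable $w\in\bigwedge^k\R^N$ put
\[
\ell_w(x,s,t)=\frac Nk\log\|w\|_{x,s,t},\qquad\psi_w(x,s,t)=\Psi_k\big(s,t,\ell_w(x,s,t)\big).
\]
The function $\ell_w$ is Lipschitz in $t$, and $m(s,t)$ is nondecreasing in $t$. Hence by \eqref{eq:order}
\begin{equation}\label{eq:ceil}
\psi_w(x,s,t)\le\psi_w(x,s,\lceil t\rceil)+O(1).
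\end{equation}

The aim of this section is the following estimate.

\begin{prop}\label{prop:linear}
For $1\le k\le n$, every nonzero decomposable $w\in\bigwedge^k\R^N$ and every $t\in\R$,
\[
\E_B\,e^{\psi_w(y,s',t)}\ll\Delta\sum_{t'\in\Z}e^{-\eta(|t-t'|-n\Delta)_+}\,e^{\psi_w(x,s,t')}.
\]
\end{prop}

Fix $w$, let $V\subset\R^N$ be the $k$-dimensional subspace it represents, and drop the subscript $w$. Define
\begin{equation}\label{eq:tau}
\tau(x,s)=\min_{P\in V\smallsetminus\{0\}}\log\frac{\max_i|P^{(i)}(x)|}{\sigma_P(x,s)}.
\end{equation}
Some nonzero $P\in V$ has $P^{(i)}(x)=0$ for all of the $k-1$ indices $i>N-k$. Hence
\begin{equation}\label{eq:taurange}
0\le\tau(x,s)\le(N-k)s.
\end{equation}
Moreover, if $P$ attains the minimum in \eqref{eq:tau}, then
\begin{equation}\label{eq:index}
\sigma_P(x,s)=e^{-is}|P^{(i)}(x)|\quad\text{implies}\quad is\le\tau(x,s).
\end{equation}
The first of three lemmas shows that $\tau$ is the value of $t$ at which the norm of $w$ starts to grow.

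\begin{lem}\label{lem:shape}
Write $\tau=\tau(x,s)$ and $\ell(t)=\ell(x,s,t)$.
\begin{enumerate}
\item[(a)] For $t\le\tau$ we have $\ell(t)=\frac Nk\log|w|+O(1)$. For $t\ge\tau$ we have $\ell(t)\ge\ell(\tau)+\frac Nk(t-\tau)-O(1)$.
\item[(b)] If $j\le N-k$, then for all $t$
\[F_j(t,\ell(t))\le F_j(\tau,\ell(\tau))-\eta|t-\tau|+O(1).\]
\item[(c)] If $1\le m\le n$ and $\tau\le ms\le t$, then
\[F_m(t,\ell(t))\le F_m(ms,\ell(ms))-\eta(t-ms)+O(1).\]
\end{enumerate}
\end{lem}

\begin{proof}
We have $\|P\|^2_{x,s,t}\asymp Q_0(P)+e^{2t}Q_s(P)$, where $Q_s(P)=\sum_ie^{-2is}|P^{(i)}(x)|^2$. Let $e^{-2t_1}\ge\dots\ge e^{-2t_k}$ be the eigenvalues of $Q_s$ with respect to $Q_0$ on $V$. Then $t_1=\tau+O(1)$ and
\begin{equation}\label{eq:kinks}
\ell(t)=\frac Nk\Big(\log|w|+\sum_{r=1}^k(t-t_r)_+\Big)+O(1).
\end{equation}
This gives (a). Part (b) follows from (a), because $\frac1j\ge\eta$ and
\[
\frac1j-\gamma_j\frac Nk=\frac{cNj-(N-k)}{jk}\le\frac{cN-1}k\le-\eta.
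\]
On all of $\R^N$ the eigenvalues are $e^{-2is}$, $0\le i\le n$. By interlacing, $t_r\le(N-k+r-1)s$. So in case (c) at least $\max(1,k-n+m)$ of the numbers $t_r$ are at most $ms+O(1)$. Since $\max(1,k-n+m)\ge k/(N-m)$, formula \eqref{eq:kinks} yields
\[\ell(t)\ge\ell(ms)+\frac N{N-m}(t-ms)-O(1).\]
It remains to note that $\frac1m-\gamma_m\frac N{N-m}=\frac{cN-1}{N-m}\le-\eta$.
\end{proof}

\begin{lem}\label{lem:first}
Write $\tau=\tau(x,s)$, $m_0=m(s,\tau)$ and $\tau'=\tau(y,s')$. Then
\[
-O(1)\le\tau'-\tau\le m_0\Delta+O(1)\ \text{ for all }y\in B,\qquad\text{and}\qquad\E_B\,e^{(\tau'-\tau)/m_0}\ll\Delta.
\]
\end{lem}

\begin{proof}
The numerator in \eqref{eq:tau} is comparable to $|P|$ at every point of $I$. By \eqref{eq:taylor}, $\sigma_P(y,s')\le\frac32\sigma_P(x,s)$ for all $P$. This gives the lower bound.

Now let $P$ attain the minimum in \eqref{eq:tau}, scaled so that $\sigma_P(x,s)=1$. Then $|P|\asymp e^\tau$. Put $\phi(u)=P(x+e^{-s}u)$. By \eqref{eq:index} and \eqref{eq:taylor} there is $i\le m_0$ with $|\phi^{(i)}(u)|\ge\frac12$ for all $y\in B$. Therefore $\sigma_P(y,s')\ge\max(|\phi(u)|,\frac12e^{-i\Delta})$, and
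\[
e^{\tau'-\tau}\ll\min\big(|\phi(u)|^{-1},e^{m_0\Delta}\big).
\]
This proves the upper bound, and also the bound for the average if $i=0$. If $i\ge1$, we use the standard sublevel estimate for a function whose $i$-th derivative is bounded away from zero. It shows that $\{u:|\phi(u)|\le r\}$ has measure $\ll r^{1/i}\le r^{1/m_0}$ for $r\le1$. Hence $\E_B\min(|\phi|^{-1/m_0},e^\Delta)\ll\Delta$.
\end{proof}

The exponent in \eqref{eq:Psi} changes at the values $t=ms$, and these need a separate estimate.

\begin{lem}\label{lem:ray}
If $1\le m\le n$ and $\tau(x,s)\le ms$, then
\[
\E_B\exp F_m\big(ms',\ell(y,s',ms')\big)\ll\Delta\exp F_m\big(ms,\ell(x,s,ms)\big).
\]
\end{lem}

\begin{proof}
Put $R(y)=\|w\|_{y,s',ms'}/\|w\|_{x,s,ms}$ and $\beta=\gamma_mN/k$. Since $F_m(ms,\ell)=s-\gamma_m\ell$, we have to show that
\begin{equation}\label{eq:raygoal}
\E_B\,R^{-\beta}\ll\Delta e^{-\Delta}.
\end{equation}
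Let $\Theta_yP=\big(e^{(m-i)_+s}P^{(i)}(y)\big)_{0\le i\le n}$. Identify the first $m+1$ coordinates with polynomials $q$ of degree at most $m$ by means of $q\mapsto(q(0),\dots,q^{(m)}(0))$. Let $E_u$ act on these by $q\mapsto q(\cdot+u)$, and trivially on the remaining $n-m$ coordinates. By Taylor's formula, and because $|P|\ll|\Theta_xP|$,
\[
\Theta_y=(E_u+o(1))\,\Theta_x
\]
uniformly as $s\to\infty$. Scale $w$ so that $v=\Theta_xw$ is a unit vector, and put $A=\diag(e^{(m-i)_+\Delta})$. Then
\begin{equation}\label{eq:R}
R(y)\asymp\big|A\big(E_uv+o(1)\big)\big|\gg1.
\end{equation}

Denote the coordinates of $v$ by $v_S$, where $S\subset\{0,\dots,n\}$ has $k$ elements. Let $P$ attain the minimum in \eqref{eq:tau}, and let $i$ be an index as in \eqref{eq:index}. The hypothesis $\tau\le ms$ shows that $i\le m$ and that the $i$-th coordinate of $\Theta_xP$ is a largest one. So the orthogonal projection of the $i$-th basis vector to $\Theta_xV$ has squared length at least $1/N$. This squared length equals $\sum_{S\ni i}v_S^2$. Hence $|v_S|\gg1$ for some $S$ containing $i$.

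Let $S''=S\smallsetminus\{0,\dots,m\}$ and $r=k-\#S''$. Then
\begin{equation}\label{eq:rk}
1\le r\le m+1,\qquad k\le n-m+r.
\end{equation}
Contract $v$ with the coordinate functionals indexed by $S''$, and project to the first $m+1$ coordinates. The result is a decomposable vector $q_1\wedge\dots\wedge q_r$ of length $\asymp1$, where the $q_j$ are polynomials of degree at most $m$. Up to sign, the coordinate of $E_uv$ with index $\{0,\dots,r-1\}\cup S''$ is the Wronskian $W(u)$ of $q_1,\dots,q_r$. The map $A$ multiplies this coordinate by $e^{a\Delta}$, where
\[
a=m+(m-1)+\dots+(m-r+1).
\]
Expanding the Wronskian shows that $\deg W\le a$. Linearly independent polynomials have a nonzero Wronskian, so by compactness of the Grassmannian the largest coefficient of $W$ is $\gg1$ in absolute value. Factoring $W$, we find that $|W(u)|\gg d(u)^a$ for $|u|\le1$, where $d(u)$ is the minimum of $1$ and the distances from $u$ to the complex roots of $W$. As $s$ is large in terms of $\Delta$, we may assume that $e^{a\Delta}$ times the error term in \eqref{eq:R} is at most $1$. Then
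\[
R(y)\gg\max\big(1,e^\Delta d(u)\big)^a.
\]
Since $\E_B\min(1,e^{-\Delta}/d)\ll\Delta e^{-\Delta}$, the estimate \eqref{eq:raygoal} will follow once we know that $\beta a\ge1$.

As $c<\frac1{n+2}$, it is enough to check that
\begin{equation}\label{eq:numerical}
\frac{(n+1)(n+2-m)}{n+2}\cdot\frac am\ \ge\ k.
\end{equation}
For $r=1$ we have $a=m$, and the left side is at least $n+1-m$. For $r=m$ and for $r=m+1$ we have $a/m=(m+1)/2$. Since $(n+2-m)(m+1)\ge2(n+1)$, the left side is then at least $(n+1)^2/(n+2)>n$. This settles the case $r=m+1$, because $k\le n$. The left side is concave in $r$, so the bounds at $r=1$ and $r=m$ show that it is at least $n-m+r$ for $1\le r\le m$. In view of \eqref{eq:rk}, this proves \eqref{eq:numerical}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Let $\tau,\tau',m_0$ be as in Lemma~\ref{lem:first}, and write $\ell'=\ell(y,s',t)$ and $m=m(s',t)$. Put $j=m_0$ if $\ell(x,s,\tau)\ge\tau$, and $j=N-k$ otherwise. Then $\psi(x,s,\tau)=F_j(\tau,\ell(x,s,\tau))$, and $m_0\le j\le N-k$ by \eqref{eq:taurange}. Parts (a) and (b) of Lemma~\ref{lem:shape} give
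\[
F_j(t,\ell')\le\psi(x,s,\tau)+\frac{\tau'-\tau}j-\eta|t-\tau'|+O(1).
\]
Hence, by Lemma~\ref{lem:first},
\begin{equation}\label{eq:caseI}
\E_B\,e^{F_j(t,\ell')}\ll\Delta\,e^{-\eta(|t-\tau|-n\Delta)_+}\,e^{\psi(x,s,\tau)}.
\end{equation}
If $m\le j$, then $\psi(y,s',t)\le F_j(t,\ell')$ for all $y$ by \eqref{eq:order}. The proposition then follows from \eqref{eq:caseI} and \eqref{eq:ceil}.

Suppose that $m>j$. By \eqref{eq:order} we still have
\[\psi(y,s',t)\le\max\big(F_j(t,\ell'),F_m(t,\ell')\big).\]
As $m\ge2$, we have $t\ge ms'$. As $m>m_0$, we have $\tau<ms$, and Lemma~\ref{lem:first} gives $\tau'\le ms'$ because $\Delta$ is large. Lemma~\ref{lem:shape}(c) at $(y,s')$ and Lemma~\ref{lem:ray} now yield
\begin{equation}\label{eq:caseII}
\E_B\,e^{F_m(t,\ell')}\ll\Delta\,e^{-\eta(t-ms')}\,e^{F_m(ms,\ell_*)},\qquad\text{where }\ell_*=\ell(x,s,ms).
\end{equation}
We claim that $F_m(ms,\ell_*)\le\psi(x,s,ms)+O(1)$. If $\ell_*\ge ms$, this holds by definition. If $\ell_*<ms$ and $m\ge N-k$, it follows from \eqref{eq:order}. In the remaining case $\ell_*<ms$ and $j<m<N-k$. Then $\ell(x,s,\tau)\ge\tau$ by the choice of $j$, so Lemma~\ref{lem:shape}(a) gives $\ell_*\ge ms-O(1)$. Both $F_m(ms,\ell_*)$ and $\psi(x,s,ms)$ therefore equal $cms+O(1)$, and the claim is proved.

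Finally, $t-ms'\ge(|t-ms|-n\Delta)_+$. The proposition follows from \eqref{eq:caseI}, \eqref{eq:caseII} and \eqref{eq:ceil}.
\end{proof}

\section{Construction of the height function}\label{sec:height}

For a subgroup $L\subset\Z^N$ let $w_L$ be the exterior product of a basis, and put $\|L\|_{x,s,t}=\|w_L\|_{x,s,t}$. The trivial subgroup is given norm $1$. By \eqref{eq:normsigma} and \eqref{eq:taylor} we can fix $K=K(\Delta)>0$ such that
\begin{equation}\label{eq:K}
\big|\log\|L\|_{y,s',t}-\log\|L\|_{x,s,t}\big|<K
\end{equation}
for all $L$, $s$, $t$ and all $x,y\in B$. If $L$ has rank $k$, put $\tilde w_L=e^{Kk(N-k)}w_L$. Weights of this form are used in \cite{EMM,BQ} to isolate a single subgroup. Define
\[
v(x,s,t)=\max_L\psi_{\tilde w_L}(x,s,t),
\]
where $L$ runs over the primitive subgroups of ranks $1,\dots,n$. The maximum exists, since in each rank it is attained by a subgroup of least norm. Our height function is
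\begin{equation}\label{eq:alpha}
\alpha(x,s)=e^{-cs}\sum_{t\in\Z}e^{v(x,s,t)}.
\end{equation}

\begin{prop}\label{prop:height}
The function $\alpha$ has the following properties.
\begin{enumerate}
\item[(a)] For each $s$ it is bounded on $I$.
\item[(b)] For every $M$ there is $\varepsilon=\varepsilon(M,\Delta)>0$ such that $\lambda(f(x),s)<\varepsilon$ implies $\alpha(x,s)\ge M$.
\item[(c)] There is $C_0\ge1$, independent of $\Delta$, such that
\[
\E_B\,\alpha(y,s+\Delta)\le C_0\Delta^2e^{-c\Delta}\,\alpha(x,s)+C_0.
\]
\end{enumerate}
\end{prop}

The additive constant in (c) comes from the whole lattice $\Z^N$, to which we attach the quantity
\[
v_0(s,t)=F_{m(s,t)}\big(t,D(s,t)\big).
\]

\begin{lem}\label{lem:floor}
For all $s>0$ and $t\in\R$ we have $v_0(s,t)\le cs-\eta|t-s|$.
\end{lem}

\begin{proof}
For $t\le s$ we have $D(s,t)=t_+\ge t$, so $v_0\le ct$. For $t\ge s$ and $m=m(s,t)$ we have $D(s,t)=\frac{m(m+1)}2s+(m+1)(t-ms)$. A direct computation gives
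\[
cs-v_0(s,t)=\frac{1-c(m+2)}2\,(m-1)s+\big(1-c(m+1)\big)(t-ms).
\]
This is at least $\frac12(1-c(n+2))(t-s)\ge\eta(t-s)$.
\end{proof}

\begin{lem}\label{lem:isolation}
Suppose that $v(x,s,t)\ge v_0(s,t)$, and let $L$ attain the maximum which defines $v(x,s,t)$. Then every other primitive subgroup $L'$ of the same rank satisfies $\|L'\|_{x,s,t}\ge e^{2K}\|L\|_{x,s,t}$.
\end{lem}

\begin{proof}
Write $v(x,s,t)=ct+h$ and $m=m(s,t)$. For $0\le k\le N$ define
\[
b(k)=\frac kN\Big(t-\frac h{\gamma_m}\Big)\ \text{ if }h\le0,\qquad
b(k)=\frac kN\Big(t-\frac{h(N-k)}{1-c(N-k)}\Big)\ \text{ if }h>0.
\]
The function $b$ is convex. This is clear if $h\le0$. If $h>0$, put $z=1-c(N-k)$ and $z_0=1-cN>0$. Then
\[
\frac{k(N-k)}{1-c(N-k)}=c^{-2}\Big(1+z_0-z-\frac{z_0}z\Big),
\]
which is concave in $z>0$.

We claim that every subgroup $\Lambda\subset\Z^N$ of rank $k$ satisfies
\begin{equation}\label{eq:barrier}
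\log\|\Lambda\|_{x,s,t}\ge b(k)-Kk(N-k),
\end{equation}
with equality for $\Lambda=L$. We may assume that $\Lambda$ is primitive. For $1\le k\le n$, inequality \eqref{eq:barrier} is a restatement of $\psi_{\tilde w_\Lambda}\le v$. For $k=0$ both sides vanish. For $k=N$ it reads $D(s,t)\ge b(N)$. If $h\le0$, this is the hypothesis $v\ge v_0$. If $h>0$, it is the inequality $D(s,t)\ge t$.

Now let $L$ have rank $k$. The subgroups $L\cap L'$ and $L+L'$ have ranks $k-i$ and $k+i$ for some $i\ge1$. In any Euclidean norm one has $\|L\|\,\|L'\|\ge\|L\cap L'\|\,\|L+L'\|$; see \cite[Lemma~5.6]{EMM}. By \eqref{eq:barrier} and the convexity of $b$,
\[
\log\|L\|+\log\|L'\|\ge2b(k)-2Kk(N-k)+2Ki^2\ge2\log\|L\|+2K.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:height}]
(a) Every weight in \eqref{eq:norm} is at least $e^{2(t-ns)_+}$, and $|\tilde w_L|\ge1$. So $\ell_{\tilde w_L}\ge N(t-ns)_+-O(1)$ for all $L$. It follows that $v\le t+O(1)$ as $t\to-\infty$, and $v\le(cN-1)t+O_s(1)$ as $t\to+\infty$, uniformly in $x$. It also follows that each term of \eqref{eq:alpha} is bounded on $I$.

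(b) If $\lambda(f(x),s)<\varepsilon$, then some primitive $P\in\Z^N$ has $\|P\|_{x,s,s}\ll\varepsilon e^{s/N}$. For $L=\Z P$ this gives $\ell_{\tilde w_L}(x,s,s)\le s+N\log\varepsilon+O_\Delta(1)$. For small $\varepsilon$ we conclude from \eqref{eq:Psi} and \eqref{eq:ceil} that $\alpha(x,s)\gg_\Delta\varepsilon^{-N\gamma_n}$.

(c) For $t\in\Z$ and $1\le k\le n$ choose a primitive subgroup $L$ of rank $k$ for which $\|L\|_{x,s,t}$ is least, and write $w_{k,t}=\tilde w_L$. This choice does not depend on $y$. Let $y\in B$, and suppose that $v(y,s',t)\ge v_0(s',t)$. By Lemma~\ref{lem:isolation} and \eqref{eq:K}, a subgroup attaining $v(y,s',t)$ is the unique primitive subgroup of its rank with least norm at $(x,s,t)$. Hence for all $y\in B$
\[
e^{v(y,s',t)}\le e^{v_0(s',t)}+\sum_{k=1}^n\exp\psi_{w_{k,t}}(y,s',t).
\]
We average over $y$ and apply Lemma~\ref{lem:floor} and Proposition~\ref{prop:linear}. Since $\psi_{w_{k,t}}(x,s,t')\le v(x,s,t')$, we obtain
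\[
\E_B\,e^{v(y,s',t)}\ll e^{cs'-\eta|t-s'|}+\Delta\sum_{t'\in\Z}e^{-\eta(|t-t'|-n\Delta)_+}e^{v(x,s,t')}.
\]
Now sum over $t\in\Z$, using $\sum_te^{-\eta(|t-t'|-n\Delta)_+}\ll\Delta$, and multiply by $e^{-cs'}$.
\end{proof}

\section{Iterated averages and the measure estimate}\label{sec:iterate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $c<\frac1{n+2}$ is arbitrary, it suffices to prove the bound with any $c'<c$ in place of $c$. Take $\Delta$ large, with $e^\Delta\in\N$ and
\[\theta:=C_0\Delta^2e^{-c\Delta}<1.\]
Take $s_0$ large in terms of $\Delta$ and such that $|I|e^{s_0}/\rho$ is an integer. Put $s_j=s_0+j\Delta$, and let $\cP_j$ be the partition of $I$ into intervals of length $\rho e^{-s_j}$. These partitions are nested. Regard $I$ as a probability space and put
\[
Y_j=1+\E\big[\alpha(\cdot,s_j)\mid\cP_j\big].
\]
Averaging Proposition~\ref{prop:height}(c) over $x\in B$, for $B\in\cP_j$, gives
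\[\E[Y_{j+1}\mid\cP_j]\le\theta Y_j+C_0+1.\]
Let $M=(C_0+1)/\theta$ and $C_1=C_0+2$, and let $\chi_j$ be the indicator function of $\{Y_j\ge M\}$. Since $Y_j\ge1$, we get
\[
\E[Y_{j+1}\mid\cP_j]\le C_1\theta^{\chi_j}Y_j.
\]
As $\chi_j$ is $\cP_j$-measurable, induction on $J$ yields
\begin{equation}\label{eq:moment}
\E\,\theta^{-(\chi_0+\dots+\chi_{J-1})}\le\E\big[\theta^{-(\chi_0+\dots+\chi_{J-1})}Y_J\big]\le C_1^J\,\E Y_0\ll_\Delta C_1^J.
\end{equation}

By \eqref{eq:lip} and Proposition~\ref{prop:height}(b) there is $\varepsilon>0$ with the following property. If $\lambda(f(x),s)<\varepsilon$ for some $s\in[s_j,s_{j+1}]$, then $\alpha(\cdot,s_j)\ge M$ on the whole interval of $\cP_j$ containing $x$, and so $\chi_j(x)=1$. Take $J=\lceil T/\Delta\rceil$. If $f(x)\in Z(\varepsilon,\delta,T)$, it follows that $\sum_{j<J}\chi_j(x)\ge(\delta T-s_0)/\Delta$. By \eqref{eq:moment} and Markov's inequality, the set of such $x$ has measure
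\[
\ll_\Delta C_1^{T/\Delta}\theta^{\delta T/\Delta}\le\exp\Big(-c\delta T+\frac{\log(C_1C_0\Delta^2)}\Delta\,T\Big).
\]
The constants $C_0$ and $C_1$ do not depend on $\Delta$. So for $\Delta$ large enough the right side is at most $e^{-c'\delta T}$.
\end{proof}

\section{Singular points on generic affine images}\label{sec:generic}

In this section an {\sl integer form\/} is a vector $P\in\Z^N$ with $H(P)\ge1$. As in Khintchine's construction of singular vectors and its extension in \cite{KMW}, we pass from one rational hyperplane to the next, using the following criterion. If $P_1,P_2,\dots$ are integer forms and
\begin{equation}\label{eq:chain}
|P_j(\xi)|\,H(P_{j+1})^n\to0,
\end{equation}
then $\xi$ is singular. Indeed, if the heights are bounded, then some $P_j$ vanishes at $\xi$. Otherwise, given a large $Q$, take the first $j$ with $H(P_{j+1})>Q$. Then $j\to\infty$ with $Q$, and $P_j$ solves \eqref{eq:sing}. Our hyperplanes will alternately cross the curve and osculate it.

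Consider pairs $(P,J)$, where $P$ is an integer form and $J\subset I$ is a closed interval with rational endpoints. Call such a pair a {\sl crossing\/} for $g\in\Aff(\R^n)$ if $P\circ g\circ f$ takes nonzero values of opposite signs at the endpoints of $J$. For $i\in\N$, call the pair {\sl $i$-refinable\/} for $g$ if there are an integer form $P_0$, a number $\varrho\in(0,1/i)$, and a nonempty finite family of at least $\varrho^{-n/N+1/i}$ crossings $(P',J')$ for $g$ with the following properties. The intervals $J'$ lie in $J$, have length less than $\varrho$, and are at mutual distances greater than $\varrho$. Moreover,
\begin{equation}\label{eq:refine}
|P(\xi)|\,H(P_0)^n<1/i,\qquad|P_0(\xi)|\,H(P')^n<1/i\qquad\text{for }\xi\in g(f(J')).
\end{equation}
Being a crossing and being $i$-refinable are both open conditions on $g$.

\begin{lem}\label{lem:refine}
If $(P,J)$ is a crossing for $g$ and $i\in\N$, then $(P,J)$ is $i$-refinable for some $g'$ arbitrarily close to $g$.
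\end{lem}

\begin{proof}
Replace $f$ by $g\circ f$. Choose $x_0$ in the interior of $J$ with $P(f(x_0))=0$. Let $\Pi$ be the hyperplane through $f(x_0)$ parallel to $f'(x_0),\dots,f^{(n-1)}(x_0)$. Choose a rational point of $\{P=0\}$ near $f(x_0)$, and a rational hyperplane $\{P_0=0\}$ through it which is close to $\Pi$. After applying an affine map close to the identity, we may assume that $P(f(x_0))=0$ and $\Pi=\{P_0=0\}$. Then $P_0\circ f$ vanishes at $x_0$ to order exactly $n$.

Permuting coordinates, assume that the last coefficient of $P_0$ is nonzero. Let $\bar f=(f_1,\dots,f_{n-1})$. As $f'(x_0)$ is nonzero and parallel to $\Pi$, we have $\bar f'(x_0)\ne0$. For $z\in[0,\kappa]^{n-1}$ let $f_z$ be the translate of $f$ by the vector parallel to $\Pi$ whose first $n-1$ coordinates are $z$. Then $P_0\circ f_z=P_0\circ f$. Fix a small $\kappa\in(0,1)$ such that the first inequality in \eqref{eq:refine} holds at $\xi=f_z(x)$ for all these $z$ and all $x$ near $x_0$.

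Let $\varepsilon_1\in(0,1)$ be small, and let $H$ be an integer which is large in terms of $\varepsilon_1$. In the rest of this proof the implied constants may depend on all earlier choices, but not on $\varepsilon_1$ or $H$. Put
\[
J_H=\Big[x_0+\frac{\varepsilon_1}H,\ x_0+\frac{2\varepsilon_1}H\Big],\qquad J_H^+=\Big[x_0+\frac{\varepsilon_1}{2H},\ x_0+\frac{3\varepsilon_1}H\Big].
\]
On $J_H^+$ we have
\begin{equation}\label{eq:P0}
|P_0\circ f|\asymp\varepsilon_1^nH^{-n},\qquad|(P_0\circ f)'|\ll H^{1-n}.
\end{equation}

For $\zeta\in\R^{n-1}$ consider the unimodular lattice
\[
\Lambda_\zeta=\big\{\big(H^{n-1}(r_0+\mathbf r\cdot\zeta),\ \mathbf r/H\big):r_0\in\Z,\ \mathbf r\in\Z^{n-1}\big\}\subset\R^n.
\]
Call $\zeta$ good if $\Lambda_\zeta$ has no nonzero vector of supremum norm less than $\varepsilon_0$, where $0<\varepsilon_0<1$. Summing over $\mathbf r$, we see that the points of any unit cube which are not good have measure at most $2\cdot3^{n-1}\varepsilon_0^n$. Fix $\varepsilon_0$ so that this is at most $\kappa^{n-1}/2$. By Fubini's theorem there is $z\in[0,\kappa]^{n-1}$ such that the set
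\[J^*=\{x\in J_H:\bar f(x)+z\text{ is good}\}\]
has measure at least $|J_H|/2$. We show that $(P,J)$ is $i$-refinable for the curve $f_z$.

Let $x\in J^*$. By Minkowski's second theorem, $\Lambda_{\bar f(x)+z}$ contains $n$ linearly independent vectors of norm $\ll1$. Their determinant is at least $1$ in absolute value, so one of them has $|\mathbf r\cdot\bar f'(x)|\gg H$. Let $R=(r_0,\mathbf r,0)$ be the corresponding integer form. It satisfies $H(R)\ll H$ and $|R(f_z(x))|\ll H^{1-n}$. For $a=1,\dots,H$ put
\[\phi_a=(R+aP_0)\circ f_z.\]
By \eqref{eq:P0} and the bound $|(R\circ f_z)''|\ll H$, we have $|\phi_a'|\asymp H$ throughout $J_H^+$, and $|\phi_a(x)|\ll H^{1-n}$. Since $n\ge2$ and $H$ is large, $\phi_a$ has a simple zero $x_a\in J_H^+$ with $|x_a-x|\le C_2H^{-n}$, where $C_2\ll1$. For $a'\ne a$ we have
\[|\phi_{a'}(x_a)|=|a-a'|\,|P_0(f(x_a))|\gg\varepsilon_1^nH^{-n},\]
and therefore $|x_a-x_{a'}|\gg\varepsilon_1^nH^{-N}$.

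Now let $x$ run over a maximal $3C_2H^{-n}$-separated subset of $J^*$. It has $\gg\varepsilon_1H^{n-1}$ elements. We obtain $\gg\varepsilon_1H^n$ zeros at mutual distances greater than $3\varrho$, where $\varrho\asymp\varepsilon_1^nH^{-N}$. Enclose each of them in an interval $J'\subset J_H^+$ with rational endpoints and length less than $\varrho$, on which the corresponding form $P'=R+aP_0$ changes sign. On $J'$ we have $|P_0\circ f_z|\,H(P')^n\ll\varepsilon_1^n$, which is less than $1/i$ if $\varepsilon_1$ is small. With $\varepsilon_1$ fixed and $H$ large, we have $\varrho<1/i$, and the number of intervals exceeds $\varrho^{-n/N+1/i}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
By Lemma~\ref{lem:refine}, for each triple $P,J,i$ the set of $g$ for which $(P,J)$ is a crossing but is not $i$-refinable is nowhere dense. There are countably many triples. So for a residual set of $g$, every crossing is $i$-refinable for every $i$.

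Fix such a $g$. Start with any crossing; one exists because the curve is not constant. At step $i$ replace every crossing obtained so far by the crossings of an $i$-refinement. Let $X$ be the compact set of points which lie in an interval of each generation. By \eqref{eq:refine}, each point of $g(f(X))$ admits a sequence of integer forms satisfying \eqref{eq:chain}. Hence $X\subset X_g$.

An open set which meets $X$ contains an interval of the construction. For every large $i$ it therefore contains at least $\varrho^{-n/N+1/i}$ points of $X$ which are $\varrho$-separated, for some $\varrho<1/i$. So every nonempty relatively open subset of $X$ has upper box dimension at least $n/N$. If $X$ is covered by countably many closed sets, one of them contains such a subset by Baire's theorem. This proves that $\dim_PX\ge n/N$.

For the Hausdorff dimension we use the covering theorem \cite[Theorem~1.5]{KKLM} for one linear form. It implies that for every large $t$ there is $\varepsilon>0$ with the following property. For $0<\delta<1$ and $M\in\N$, consider those $\xi$ in a given unit ball for which $\lambda(\xi,Ntj)\le\varepsilon$ for at least $\delta M$ values of $j\in\{1,\dots,M\}$. They can be covered by $O(t^{3M}e^{(N-\delta)ntM})$ balls of radius $e^{-NtM}$.

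Fix $d>1/N$. Taking $t$ large and $\delta$ close to $1$, we find $\varepsilon>0$ such that the closed sets
\[
A_a=\{\xi\in\R^n:\lambda(\xi,s)\le\varepsilon\text{ for all }s\ge a\},\qquad a\in\N,
\]
have Hausdorff dimension less than $n-1+d$. Then $A_a\times I$ has zero $(n+d)$-dimensional Hausdorff measure. By Eilenberg's inequality \cite[Theorem~7.7]{Mat}, almost every fiber of a Lipschitz map from this set to $\R^n$ has zero $d$-dimensional measure. Apply this to the map $(\xi,x)\mapsto\xi-g(f(x))$. It shows that almost every translate $g'$ of any given $g$ makes the set
\[X_{g',a}=\{x\in I:g'(f(x))\in A_a\}\]
null for $d$-dimensional measure.

For $i\in\N$, consider the set of $g$ for which $X_{g,a}$ has a cover by open intervals $U_j$ with $\sum|U_j|^d<1/i$. We have just seen that it is dense. It is also open, because $A_a$ is closed and $I\smallsetminus\bigcup U_j$ is compact. Intersect these sets over $a$, $i$ and a sequence of values $d\downarrow1/N$. Since $X_g\subset\bigcup_aX_{g,a}$ for each $d$, we obtain $\dim_HX_g\le1/N$ for a residual set of $g$.
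\end{proof}

\end{document}
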